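\documentclass[twoside, 12pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[top=2cm, bottom=2cm, left=1.8cm, right=1.8cm]{geometry}
\usepackage[colorlinks, linkcolor=blue, citecolor=blue]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\rind}{r_{\mathrm{ind}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{problem}{Problem}
\newtheorem{claim}{Claim}

\begin{document}
\title{\textbf{Every Ramsey Graph is Induced Ramsey,\\ and Explicit Hosts of Optimal Order}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The induced Ramsey number $\rind(G,H)$ is the least order of a host graph in which every red/blue edge-coloring produces a red induced $G$ or a blue induced $H$. Upper bounds with exponents of the optimal order have recently been found for these numbers, always with a random host. We show that randomness is not needed. In every $2$-edge-coloring of \emph{any} $N$-vertex graph with no clique or independent set larger than $C\log N$, one color contains all graphs on $c\log N$ vertices as induced subgraphs, where $c=c(C)>0$. This strengthens both the Pr\"omel--R\"odl theorem and the exponential bound conjectured by Erd\H{o}s. We also prove that every Paley graph of order at least $2^{100k}$ is induced Ramsey for all $k$-vertex graphs, and we construct explicit hosts of order $(2t/k)^{O(k)}$ for all $G$ and $H$ with $|V(G)|=k\le t=|V(H)|$. For $r$ small graphs against one large graph, we reduce the known exponent from $O(r^2k^2)$ to $O(rk)$.
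\end{abstract}

\section{Introduction}
We consider only finite simple graphs, and we write $\overline\Gamma$ for the complement of a graph $\Gamma$. For $A,B\subseteq V(\Gamma)$, which may overlap, $e_\Gamma(A,B)$ is the number of ordered pairs $(x,y)\in A\times B$ with $xy\in E(\Gamma)$. An \emph{$m$-clique} is an ordered $m$-tuple of pairwise adjacent vertices. Logarithms have base $2$.

The \emph{induced Ramsey number} $\rind(G,H)$ is the least order of a graph $\Gamma$ such that every red/blue coloring of $E(\Gamma)$ yields an induced copy of $G$ with all edges red or an induced copy of $H$ with all edges blue. Its finiteness is a theorem of Deuber \cite{Deuber}, Erd\H{o}s, Hajnal and P\'osa \cite{EHP}, and R\"odl \cite{Rodl}. We say that a subgraph $R$ of $\Gamma$ is \emph{$k$-universal in $\Gamma$} if every $k$-vertex graph has an induced copy in $\Gamma$ whose edges all lie in $R$. We call $\Gamma$ a \emph{$(k,r)$-host} if every $r$-coloring of $E(\Gamma)$ has a color class that is $k$-universal in $\Gamma$.

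In the diagonal case, Erd\H{o}s \cite{E75} conjectured that $\rind(G,G)\le 2^{O(k)}$ for every $k$-vertex graph $G$. Kohayakawa, Pr\"omel and R\"odl \cite{KPR} obtained the bound $2^{O(k\log^2k)}$, and Fox and Sudakov \cite{FS08} showed that pseudorandom graphs of this order, such as Paley graphs, are $(k,2)$-hosts. Conlon, Fox and Sudakov \cite{CFS} lowered the order to $2^{O(k\log k)}$. Arag\~ao, Campos, Dahia, Filipe and Marciano \cite{ACDFM} then proved the conjecture, by showing with hypergraph containers that almost every graph of order $r^{Crk}$ is a $(k,r)$-host.

In the off-diagonal case, let $|V(G)|=k\le t=|V(H)|$. Kohayakawa, Pr\"omel and R\"odl \cite{KPR} conjectured that $\rind(G,H)$ is polynomial in $t$ for fixed $G$. Zhong, Kashima and Mao \cite{ZKM} and, independently, Andrades, Campos, Filipe and Kats \cite{ACFK} proved the bound $t^{O(k^2)}$. The latter authors also obtained $t^{O(r^2k^2)}$ for $r$ graphs of order $k$ against one graph of order $t\ge Cr$. Nenadov \cite{Nenadov} improved the two-color bound to $(2t/k)^{O(k)}$, and Yang \cite{Yang} gave another proof. For complete graphs this is best possible up to the constant in the exponent.

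The proofs of these optimal bounds use the randomness of the host in an essential way: they take a union bound over very many partial colorings or containers. They do not say whether any particular graph is a host, and they leave the following problem.

\begin{problem}\label{prob}
Which deterministic properties force a graph of order $2^{O(k)}$ to be a $(k,2)$-host? Can the optimal diagonal and off-diagonal bounds be attained by explicit graphs?
\end{problem}

To our knowledge, the smallest explicit $(k,2)$-hosts so far were those of \cite{CFS}. For three or more colors, the exponent known for pseudorandom hosts was at least quadratic in $k$ \cite{FS09}.

We answer both questions. An $N$-vertex graph is \emph{$C$-Ramsey} if it has no clique or independent set on more than $C\log N$ vertices. Pr\"omel and R\"odl \cite{PR} proved that such a graph contains all graphs on $c\log N$ vertices as induced subgraphs. Our first result is that this remains true inside one color of any edge-coloring.

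\begin{theorem}\label{thm:ramsey}
For every $C>0$ there is $c>0$ such that every $C$-Ramsey graph on $N$ vertices is a $(k,r)$-host for all $k,r\ge2$ with $rk\log r\le c\log N$.
\end{theorem}

For fixed $r$ this is optimal up to the value of $c$, because a $(k,r)$-host contains $K_k$. Almost every graph is $2$-Ramsey, so Theorem~\ref{thm:ramsey} contains the main theorem of \cite{ACDFM} as well as that of \cite{PR}. Applying those two theorems one after the other would only give $k$ of order $\log\log N$. In fact, all that is needed is that no large set is very sparse or very dense.

\begin{theorem}\label{thm:density}
Let $k,r\ge2$, $0<\varepsilon\le1/2$ and $\delta=(\varepsilon/r)^{100rk\log(1/\varepsilon)}$. Let $\Gamma$ be an $N$-vertex graph such that $e_\Gamma(U,U)\ge\varepsilon|U|^2$ and $e_{\overline\Gamma}(U,U)\ge\varepsilon|U|^2$ for every $U\subseteq V(\Gamma)$ with $|U|\ge\delta N$. Then $\Gamma$ is a $(k,r)$-host.
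\end{theorem}

For fixed $r$, this $\delta$ has the same form as in the theorem of Fox and Sudakov \cite{FS08} for uncolored graphs. For pseudorandom graphs we also count the copies.

\begin{theorem}\label{thm:paley}
Let $k,r\ge2$, and let $\Gamma$ be an $N$-vertex graph such that
\[
\bigl|e_\Gamma(A,B)-\tfrac12|A||B|\bigr|\le\lambda\sqrt{|A||B|}\qquad\text{for all }A,B\subseteq V(\Gamma),
\]
where $\lambda\le r^{-25rk}N$. Then in every $r$-coloring of $E(\Gamma)$, some color contains at least $(r^{-24rk}N)^k$ labeled induced copies of each $k$-vertex graph. In particular, every Paley graph of order at least $r^{50rk}$ is a $(k,r)$-host.
\end{theorem}

Our last result treats the off-diagonal case. Here \emph{explicit} means that, given $H$, adjacency in the $N$-vertex host can be decided deterministically in time polynomial in $t$ and $\log N$.

\begin{theorem}\label{thm:off}
There is an absolute constant $C$ such that the following hold for every graph $H$ on $t\ge2$ vertices.
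\begin{enumerate}
\item[\upshape(i)] For $2\le k\le t$, there is an explicit graph $\Gamma$ of order at most $(2t/k)^{Ck}$ such that, in every red/blue coloring of $E(\Gamma)$ with no blue induced $H$, the red graph is $k$-universal in $\Gamma$.
\item[\upshape(ii)] For $k\ge2$ and $r\ge1$, there is an explicit graph $\Gamma$ of order at most $(rt)^{Crk}$ such that, in every coloring of $E(\Gamma)$ with blue and $r$ further colors and with no blue induced $H$, one of the further colors is $k$-universal in $\Gamma$.
\end{enumerate}
\end{theorem}

The numerical bounds in Theorems~\ref{thm:paley} and~\ref{thm:off}(i) were known for random hosts, so what is new there is the host. The bound in Theorem~\ref{thm:off}(ii) improves that of \cite{ACFK} even if random hosts are allowed. We have not tried to optimize any constant.

All four theorems rest on Lemma~\ref{lem:key}, which turns many monochromatic $2k$-cliques into induced copies of all $k$-vertex graphs. Its starting point is the counting lemma of \cite{ZKM}, where the nonedges of $G$ are handled one at a time. Its use of extra clique vertices to certify that a vertex has many possible images is related to the method of Dragani\'c and Sudakov \cite{DS} for non-induced embeddings. A reduction from induced copies to cliques, by containers and for a random host, appears in \cite{ACFK}.

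\section{Deterministic counting lemmas}\label{sec:counting}

Write $[m]=\{1,\ldots,m\}$. A pair $(V_1,V_2)$ of vertex sets, possibly equal, is \emph{$(\beta,\sigma)$-dense} in a graph $Z$ if $e_Z(A,B)\ge\sigma|A||B|$ for all $A\subseteq V_1$ and $B\subseteq V_2$ with $|A|\ge\beta|V_1|$ and $|B|\ge\beta|V_2|$.

In \cite{ZKM}, the error made at each nonedge is measured against $N^k$. The number of copies of $G$ may be as small as $2^{-\Omega(k^2)}N^k$, and this forces a quadratic exponent. We measure the error instead against the count of the same configuration with one vertex deleted. An extremal choice keeps these two counts within a factor that is only exponential in $k$.

\begin{lemma}\label{lem:key}
Let $k\ge2$, let $R$ be a spanning subgraph of $\Gamma$, and let $V_1,\ldots,V_{2k}\subseteq V(\Gamma)$ be nonempty sets, not necessarily distinct. Let $\beta,\gamma,\theta\in(0,1]$ satisfy $\beta\le\gamma\theta^{3/2}/16$. Suppose that
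\begin{enumerate}
\item[\upshape(i)] the proportion of tuples in $V_1\times\cdots\times V_{2k}$ that are cliques of $R$ is at least $\gamma^k$;
\item[\upshape(ii)] for $i\ne j$ the pair $(V_i,V_j)$ is $(\beta,\sigma_{ij})$-dense in $\overline\Gamma$, where $\sigma_{ij}=\sigma_{ji}\in(0,1]$, and $\prod_{j\ne i}(\sigma_{ij}/2)\ge\theta$ for every $i$.
\end{enumerate}
Then $R$ is $k$-universal in $\Gamma$. If every $V_i$ equals $V(\Gamma)$, then each $k$-vertex graph has at least $(\beta|V(\Gamma)|)^k$ labeled induced copies in $\Gamma$ with all edges in $R$.
\end{lemma}

\begin{proof}
Fix a $k$-vertex graph $G$. A \emph{scheme} is a triple $(S,\phi,P)$, where $S\subseteq[2k]$, the map $\phi:V(G)\to S$ is injective, and $P$ is a set of nonedges of $G$. The indices of $S$ outside the image of $\phi$ are \emph{spare}. A tuple $(x_i)\in\prod_{i\in S}V_i$ \emph{obeys} the scheme if
\begin{itemize}
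\item $x_{\phi(u)}x_{\phi(v)}\in E(R)$ for every $uv\in E(G)$;
\item $x_cx_i\in E(R)$ for every spare index $c$ and every $i\in S\setminus\{c\}$;
\item $x_{\phi(u)}x_{\phi(v)}\in E(\overline\Gamma)$ for every $uv\in P$.
\end{itemize}
Let $T$ be the proportion of tuples that obey the scheme. Define its \emph{value} to be
\[
\Phi=\frac{T\,K^{|S|-k}}{\pi},\qquad\text{where}\qquad
K=\frac{2}{\gamma\theta^{1/2}}\quad\text{and}\quad
\pi=\prod_{uv\in P}\frac{\sigma_{\phi(u)\phi(v)}}2 .
\]
By (ii), the factors of $\pi$ that involve a given vertex of $G$ have product at least $\theta$. Hence $\pi\ge\theta^{k/2}$.

Choose a scheme $(S,\phi,P)$ of maximum value. By (i), a scheme with $S=[2k]$ and $P=\emptyset$ has value at least $\gamma^kK^k=2^k\theta^{-k/2}$. A scheme with no spare index has value at most $\theta^{-k/2}$. Thus our scheme has a spare index $c$, and
\begin{equation}\label{eq:T}
T\ge\frac{\Phi\,\pi}{K^k}\ge\gamma^k\theta^{k/2}\ge\beta^k>0.
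\end{equation}

For $u\in V(G)$, let $T_u$ be the proportion of tuples indexed by $S\setminus\{\phi(u)\}$ that satisfy all conditions not involving the index $\phi(u)$.

\begin{claim}\label{clm:stable}
For every $u\in V(G)$, we have $T_u\le KT/\theta$.
\end{claim}

\begin{proof}
Form a new scheme by deleting $\phi(u)$ from $S$, mapping $u$ to $c$, and deleting from $P$ all pairs that contain $u$. In a tuple counted by $T_u$, the vertex $x_c$ is joined in $R$ to all the other coordinates. So every such tuple obeys the new scheme. The new scheme has one index fewer, and its product $\pi'$ satisfies $\pi'\le\pi/\theta$. By maximality,
\[
\frac{T_u\,K^{|S|-k-1}}{\pi/\theta}\le\frac{T\,K^{|S|-k}}{\pi},
\]
which is the claim.
\end{proof}

Suppose that some nonedge $uv$ of $G$ is not in $P$, and put $i=\phi(u)$ and $j=\phi(v)$. Choose the coordinates indexed by $S\setminus\{i,j\}$ independently and uniformly at random. If they violate a condition among themselves, let $A=B=\emptyset$. Otherwise, let $A\subseteq V_i$ and $B\subseteq V_j$ be the sets of values of $x_i$ and $x_j$ that satisfy all conditions with the chosen coordinates. No condition involves both $i$ and $j$, so the completions that obey the scheme form exactly the set $A\times B$. With $a=|A|/|V_i|$ and $b=|B|/|V_j|$, we therefore have
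\[
T=\E(ab),\qquad T_u=\E b,\qquad T_v=\E a .
\]
Let $T^+$ be the proportion of tuples that obey $(S,\phi,P\cup\{uv\})$. By (ii) and Claim~\ref{clm:stable},
\[
T^+\ge\sigma_{ij}\,\E\bigl(ab\,\mathbf 1_{\{a\ge\beta,\ b\ge\beta\}}\bigr)
\ge\sigma_{ij}(T-\beta T_u-\beta T_v)
\ge\sigma_{ij}T\Bigl(1-\frac{2\beta K}{\theta}\Bigr)
\ge\frac34\sigma_{ij}T .
\]
Adding $uv$ to $P$ multiplies $\pi$ by $\sigma_{ij}/2$. The new scheme thus has value at least $3\Phi/2$, a contradiction.

Hence $P$ contains every nonedge of $G$. For each tuple that obeys the scheme, the map $u\mapsto x_{\phi(u)}$ sends edges to edges of $R$ and nonedges to edges of $\overline\Gamma$. In particular it is injective, so it is an induced copy of $G$ of the required kind. Both assertions now follow from \eqref{eq:T}.
\end{proof}

To supply the cliques, we use a counting form of the Erd\H{o}s--Szekeres argument \cite{ESz}.

\begin{lemma}\label{lem:cliques}
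Let the edges of a graph be colored with $r$ colors. Let $\mathcal U_0,\ldots,\mathcal U_{rm}$ be families of vertex sets, with $\mathcal U_0$ nonempty. Suppose that for every $j<rm$ and $U\in\mathcal U_j$, there are a color $c$ and at least $s$ vertices $x\in U$ whose neighborhood of color $c$ in $U$ contains a member of $\mathcal U_{j+1}$. Then some color contains at least $s^m$ $m$-cliques.
\end{lemma}

\begin{proof}
We prove the following by induction on $M$. If $m_1,\ldots,m_r\ge0$ have sum $M\le rm$ and $U\in\mathcal U_{rm-M}$, then for some $i$ the set $U$ contains at least $s^{m_i}$ $m_i$-cliques of color $i$. This is trivial if some $m_i$ is zero. Otherwise, take the color $c$ given by the hypothesis. For each of the vertices $x$, apply the induction hypothesis inside its neighborhood of color $c$, with $m_c$ lowered by one. If some $x$ returns a color other than $c$, we are done. If not, each $x$ is the first vertex of at least $s^{m_c-1}$ $m_c$-cliques of color $c$, and again we are done.
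\end{proof}

Combining the two lemmas gives a deterministic criterion for being a host.

\begin{lemma}\label{lem:criterion}
Let $k,r\ge2$ and $\rho,\sigma\in(0,1]$, and put $\beta=(\rho/2r)^{4rk}(\sigma/2)^{5k}$. Let $\Gamma$ be a graph on a set $V$ of $N$ vertices. Suppose that $(V,V)$ is $(\beta,\sigma)$-dense in $\overline\Gamma$, and that $e_\Gamma(U,U)\ge\rho|U|^2$ whenever $|U|\ge\beta N$. Then in every $r$-coloring of $E(\Gamma)$, some color contains at least $(\beta N)^k$ labeled induced copies of each $k$-vertex graph.
\end{lemma}

\begin{proof}
Put $\eta=\rho/2r$, and let $\mathcal U_j$ consist of the sets of size at least $\eta^jN$. Let $U\in\mathcal U_j$ with $j<2rk$. Since $|U|\ge\beta N$, at least $\rho|U|/2$ vertices of $U$ have at least $\rho|U|/2$ neighbors in $U$. So, for some color $c$, at least $\eta|U|$ vertices of $U$ have at least $\eta|U|$ neighbors of color $c$ in $U$. Lemma~\ref{lem:cliques}, with $m=2k$ and $s=\eta^{2rk}N$, gives a color $R$ with at least $\eta^{4rk^2}N^{2k}$ $2k$-cliques. Now apply Lemma~\ref{lem:key} with $V_i=V$, $\sigma_{ij}=\sigma$, $\gamma=\eta^{4rk}$ and $\theta=(\sigma/2)^{2k}$. The condition on $\beta$ holds because $(\sigma/2)^{2k}\le1/16$.
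\end{proof}

For Theorem~\ref{thm:density} we must pass from density inside large sets to density between them. The next lemma is a weighted version of a standard recursion from \cite{EH,FS08,GRR}.

\begin{lemma}\label{lem:bidense}
Let $\beta,\varepsilon\in(0,1]$, $h=\lceil\log(4/\varepsilon)\rceil$ and $0<\delta\le\frac12(\beta/2)^h$. Let $Z$ be an $N$-vertex graph with $e_Z(U,U)\ge\varepsilon|U|^2$ whenever $|U|\ge\delta N$. Then there is a set $W$ with $|W|\ge(\beta/2)^hN$ such that $(W,W)$ is $(\beta,\varepsilon/16)$-dense in $Z$.
\end{lemma}

\begin{proof}
Suppose not, and put $\sigma=\varepsilon/16$. For probability measures $\mu,\mu'$ on $V(Z)$, let $Z(\mu,\mu')$ be the probability that independent samples from $\mu$ and $\mu'$ are adjacent. We show for $i=0,\ldots,h$ that every set $U$ with $|U|\ge(\beta/2)^{h-i}N$ supports a probability measure $\mu$ with
\[
\max_x\mu(x)\le\frac{(2/\beta)^i}{|U|}\qquad\text{and}\qquad Z(\mu,\mu)\le2^{-i}+4\sigma .
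\]
For $i=0$, take the uniform measure. For $i\ge1$, there are $A,B\subseteq U$ of size at least $\beta|U|$ with $e_Z(A,B)<\sigma|A||B|$. At least half of the vertices of $A$ have at most $2\sigma|B|$ neighbors in $B$. Let $\mu_1$ be the measure on these vertices given by induction. At least half of the vertices of $B$ have a neighborhood of $\mu_1$-measure at most $4\sigma$. Let $\mu_2$ be the measure on these vertices given by induction. Then $\mu=(\mu_1+\mu_2)/2$ satisfies the first bound, and
$Z(\mu,\mu)\le\frac12(2^{1-i}+4\sigma)+\frac12\cdot4\sigma=2^{-i}+4\sigma$.

Taking $i=h$, we obtain $\mu$ with $Z(\mu,\mu)\le\varepsilon/2$ and $\max_x\mu(x)\le1/s$, where $s=(\beta/2)^hN\ge2\delta N$. Form a random set $U$ by including each vertex $x$ independently with probability $s\mu(x)$. Every set $U$ satisfies $e_Z(U,U)\ge\varepsilon(|U|^2-\delta^2N^2)$, and $\E|U|^2\ge s^2$. Hence
$s^2Z(\mu,\mu)=\E\,e_Z(U,U)\ge\frac34\varepsilon s^2$, a contradiction.
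\end{proof}

\section{The affine plane}\label{sec:host}

We now construct the host for Theorem~\ref{thm:off}. In this section and the next, $t\ge2$ is a power of two and $H$ is a graph on $[t]$. Let $\mathcal B=\{2,4,8,\ldots,2t\}$ be the set of \emph{types}, and put
\[
q_b=\frac{b}{16t}\qquad(b\in\mathcal B),\qquad\text{so that}\quad\frac1{8t}\le q_b\le\frac18 .
\]

The first ingredient is a blow-up of $H$ on each line of a plane, as in \cite{BR,KPR}. We replace the random labels used there by algebraic ones. Let $\F$ be the field of order $p=t^{16}$, and let $D$ be an additive subgroup of $\F$ of index $t^2$. For $m,c\in\F$, let $L_{m,c}=\{(x,mx+c):x\in\F\}$. The \emph{label} of a point $(x,y)$ on the line $L_{m,c}$ is the coset $cx+D$.

\begin{lemma}\label{lem:labels}
If $S\subseteq\F^2$ and $|S|\ge t^{22}$, then on some line $L_{m,c}$ the points of $S$ receive all $t^2$ labels.
\end{lemma}

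\begin{proof}
For an additive character $\psi:\F\to\{\pm1\}$, let $f_\psi(m,c)=\sum_{(x,y)\in S\cap L_{m,c}}\psi(cx)$. Each point lies on $p$ of the lines. Two distinct points $(x,y)$ and $(x',y')$ lie on exactly one of them if $x\ne x'$, and on none otherwise. As $\F$ has characteristic two, this line satisfies $c(x+x')=x'y+xy'$. Therefore
\[
\sum_{m,c}f_\psi(m,c)^2=p|S|+\sum_{\substack{(x,y),(x',y')\in S\\ x\ne x'}}\psi(x'y+xy').
\]
Let $\psi$ be nontrivial. The $p^2\times p^2$ matrix with entries $\psi(x'y+xy')$ has orthogonal rows, and so has norm $p$. Its sum over $S\times S$ is thus at most $p|S|$, and at most $p|S|$ of the terms have $x=x'$. It follows that $\sum_{m,c}f_\psi^2\le3p|S|$, and so $\sum_{m,c}|f_\psi|\le p\sqrt{3p|S|}$ by the Cauchy--Schwarz inequality.

Let $\Psi$ be the set of the $t^2-1$ nontrivial characters that are trivial on $D$. Since $|S|>3t^4p$,
\[
\sum_{m,c}|S\cap L_{m,c}|=p|S|>t^2p\sqrt{3p|S|}\ge\sum_{m,c}\sum_{\psi\in\Psi}|f_\psi(m,c)| .
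\]
Hence some line has $|S\cap L_{m,c}|>\sum_{\psi\in\Psi}|f_\psi(m,c)|$. On this line, the number of points of $S$ with label $g+D$ equals $t^{-2}\bigl(|S\cap L_{m,c}|+\sum_{\psi\in\Psi}\psi(g)f_\psi(m,c)\bigr)$, which is positive for every $g$.
\end{proof}

Since $|\mathcal B|\le t$, we can fix a surjection from the set of labels onto $\mathcal B\times[t]$. Define a graph $X$ on $\F^2$ as follows. Two points form an edge \emph{of type $b$} if they lie on a common line $L_{m,c}$ and their labels on it are mapped to $(b,u)$ and $(b,v)$ for some $uv\in E(H)$. The graph $X$ has $t^{32}$ vertices. By Lemma~\ref{lem:labels},
\begin{equation}\label{eq:robust}
\begin{gathered}
\text{for every $b\in\mathcal B$, every set of at least $t^{22}$ vertices of $X$}\\
\text{contains an induced copy of $H$ whose edges all have type $b$.}
\end{gathered}
\end{equation}

The host is a blow-up of a lexicographic power of $X$, from which a pseudorandom $q_b$-fraction of the edges of type $b$ is deleted. Let $n$ be a positive integer, and put
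\[
\zeta=t^{-32n}.
\]
Let $\K$ be the field of order $Q=\zeta^{-18}$. For each $b\in\mathcal B$, fix an additive subgroup $D_b$ of $\K$ of index $1/q_b$. Set
\[
V=V(X)^n\times\K,\qquad N=|V|=\zeta^{-19}.
\]
A pair of vertices $(x_1,\ldots,x_n,z)$ and $(x'_1,\ldots,x'_n,z')$ \emph{has type $b$} if $x_i\ne x'_i$ for some $i$ and, for the least such $i$, the pair $x_ix'_i$ is an edge of $X$ of type $b$. The graph $\Gamma=\Gamma(H,n)$ on $V$ joins the two vertices if and only if they have a type $b$ and $zz'\notin D_b$.

Each subgroup above may be defined by the vanishing of initial coordinates over $\F_2$, and both fields can be constructed deterministically in polynomial time \cite{Shoup}. So $\Gamma$ is explicit.

For $0\le h\le n$, a \emph{cell of depth $h$} is a subset of $V$ obtained by fixing $x_1,\ldots,x_h$. It has $t^{-32h}N$ vertices. If $h<n$, it splits into cells of depth $h+1$, its \emph{children}, which are indexed by $V(X)$.

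\section{Properties of the explicit host}\label{sec:properties}

Throughout this section $\Gamma=\Gamma(H,n)$. We first check that the deleted pairs are evenly distributed.

\begin{lemma}\label{lem:noise}
Let $F$ and $F'$ be cells, and let $A\subseteq F$ and $B\subseteq F'$ satisfy $|A|\ge\zeta^4|F|$ and $|B|\ge\zeta^4|F'|$. For every $b\in\mathcal B$, the number of pairs in $A\times B$ whose last coordinates satisfy $zz'\in D_b$ lies between $\frac12q_b|A||B|$ and $\frac32q_b|A||B|$.
\end{lemma}

\begin{proof}
Let $f(z)$ be the proportion of the vertices of $F$ with last coordinate $z$ that lie in $A$. Define $g(z')$ in the same way for $F'$ and $B$. The number in question is
$|F||F'|\,\E_{z,z'}f(z)g(z')\mathbf 1_{D_b}(zz')$. We have $\mathbf 1_{D_b}=q_b\sum_\psi\psi$, where $\psi$ runs over the $1/q_b$ additive characters of $\K$ that are trivial on $D_b$. The trivial character contributes $q_b|A||B|$. For every other $\psi$, the matrix $(\psi(zz'))$ has norm $Q^{1/2}$, and so $|\E f(z)g(z')\psi(zz')|\le Q^{-1/2}=\zeta^9$. The total error is therefore at most $\zeta^9|F||F'|\le\zeta|A||B|\le\frac12q_b|A||B|$.
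\end{proof}

This allows us to apply Lemma~\ref{lem:key} in $\Gamma$. If an edge $vv'$ of $\Gamma$ has type $b$, write $q(v,v')=q_b$.

\begin{lemma}\label{lem:universal}
Let $k\ge2$, and let $R$ be a spanning subgraph of $\Gamma$. Suppose that $R$ has at least $(\zeta N/2)^{2k}$ cliques $(v_1,\ldots,v_{2k})$ such that
\begin{equation}\label{eq:cheap}
\prod_{j\ne i}\frac{q(v_i,v_j)}4\ge\zeta\qquad\text{for every }i\in[2k].
\end{equation}
Then $R$ is $k$-universal in $\Gamma$.
\end{lemma}

\begin{proof}
By averaging, there are cells $V_1,\ldots,V_{2k}$ of depth $n$ such that these cliques make up a proportion at least $(\zeta/2)^{2k}$ of $V_1\times\cdots\times V_{2k}$. Let $(v_1,\ldots,v_{2k})$ be one of the cliques in this product. For $i\neq j$, all pairs in $V_i\times V_j$ have the same type as $v_iv_j$. By Lemma~\ref{lem:noise}, the pair $(V_i,V_j)$ is $(\zeta^4,q(v_i,v_j)/2)$-dense in $\overline\Gamma$. Apply Lemma~\ref{lem:key} with $\beta=\zeta^4$, $\gamma=\zeta^2/4$ and $\theta=\zeta$. The condition on $\beta$ holds because $\zeta^{1/2}\le1/64$.
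\end{proof}

For the rest of this section, fix a coloring of $E(\Gamma)$ with no blue induced copy of $H$, and call every edge that is not blue \emph{red}. We need to find many red cliques.

For $w>0$, call a set $U$ \emph{$w$-thick} if it is contained in a cell $F$, of depth $h$ say, with $|U|\ge w\,t^{8h}|F|$. The set $V$ is $1$-thick, and a subset of relative size at least $\delta$ of a $w$-thick set is $\delta w$-thick. The definition forces $t^{-8h}\ge w$, so $|U|\ge w\,t^{-24h}N\ge w^4N$. In particular,
\begin{equation}\label{eq:size}
\text{every $\zeta^{1/4}$-thick set has at least $\zeta N$ vertices.}
\end{equation}

\begin{lemma}\label{lem:pair}
Let $b\in\mathcal B$, and suppose that $w'=2^{-b}t^{-11}w\ge\zeta^{1/4}$. Then every $w$-thick set $U$ contains $w'$-thick sets $A$ and $B$ such that every pair in $A\times B$ has type $b$ and every vertex of $A$ has at least $q_b|B|$ red neighbors in $B$.
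\end{lemma}

\begin{proof}
Choose a cell $F$ that maximizes $t^{-8h}|U\cap F|/|F|$, where $h$ is the depth of $F$, and put $\alpha=|U\cap F|/|F|$. Then $t^{-8h}\alpha\ge w>\zeta^{1/4}=t^{-8n}$, so $h<n$. By maximality, $U$ has relative density at most $t^8\alpha$ in each of the $t^{32}$ children of $F$. Hence it has relative density at least $\alpha/2$ in at least $t^{24}/2\ge t^{22}$ of them. By \eqref{eq:robust}, there are $t$ of these children whose indices form an induced copy of $H$ in $X$ with all edges of type $b$. Let $U_1,\ldots,U_t$ be their intersections with $U$, numbered as the vertices of $H$. Each $U_u$ is $(w/2t^8)$-thick. If $uv\in E(H)$, then all pairs in $U_u\times U_v$ have type $b$. If $u\ne v$ and $uv\notin E(H)$, then $\Gamma$ has no edges between $U_u$ and $U_v$.

Write $q=q_b$. We try to embed $H$ in blue, one vertex at a time, starting with the candidate sets $C_u=U_u$. At step $u$, call $x\in C_u$ \emph{bad for $v$} if $v>u$, $uv\in E(H)$, and $x$ has fewer than $(1-4q)|C_v|$ blue neighbors in $C_v$. If some $x\in C_u$ is not bad for any $v$, map $u$ to $x$. Then, for each neighbor $v>u$ of $u$, replace $C_v$ by its intersection with the blue neighborhood of $x$. Since $4q\le1/2$, we always have
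\[
|C_v|\ge(1-4q)^t|U_v|\ge e^{-8qt}|U_v|\ge2^{-b}|U_v| .
\]
A completed embedding would be a blue induced copy of $H$. So at some step $u$, every vertex of $C_u$ is bad for some $v$. Fix $v$ such that the set $A_0$ of vertices that are bad for $v$ has size at least $|C_u|/t$, and put $B=C_v$.

Both $A_0$ and $B$ are $(2^{-b}w/2t^9)$-thick, and hence $2w'$-thick. By \eqref{eq:size} and Lemma~\ref{lem:noise} with $F=F'=V$, at most $\frac32q|A_0||B|$ pairs in $A_0\times B$ are nonadjacent. Thus at least half of the vertices of $A_0$ have at most $3q|B|$ non-neighbors in $B$. Let $A$ be the set of these vertices. It is $w'$-thick, and each of its vertices has at least $4q|B|-3q|B|$ red neighbors in $B$.
\end{proof}

Using Lemma~\ref{lem:pair} once for each vertex of a clique costs a power of $t$ each time, and this will be enough for Theorem~\ref{thm:off}(ii). For part (i) we build cliques by joining two halves. This halving goes back to \cite{KPR}. Its combination with dependent random choice, and with a deletion rate of order $b/t$ when the clique has size $b$, follows Nenadov \cite{Nenadov}.

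Every $1$-clique is \emph{balanced}. For $b\in\mathcal B$, a $b$-clique is \emph{balanced} if its first and second halves are balanced and every edge between the two halves has type $b$.

\begin{lemma}\label{lem:balanced}
Let $k$ be a power of two with $2\le k\le t$, and put $\kappa=\log(2t/k)$. If $n\log t\ge625k\kappa$, then there are at least $(\zeta N/2)^{2k}$ balanced red $2k$-cliques.
\end{lemma}

\begin{proof}
Put $J=\log k+1$ and $b_j=2k/2^j$ for $0\le j\le J$, so that $b_0=2k$ and $b_J=1$. For $j<J$, put
\[
s_j=16(j+1)^2b_j\qquad\text{and}\qquad
\delta_j=2^{-b_j-1}\,t^{-11}\,q_{b_j}^{\,s_j}\,\zeta^{\,b_j/s_j}.
\]
Let $w_0=1$ and $w_{j+1}=\delta_jw_j$.

\begin{claim}\label{clm:budget}
We have $w_J\ge\zeta^{1/4}$.
\end{claim}

\begin{proof}
We use $\kappa\ge1$, $\log t\le\kappa J$, $J^2\le3k$ and $\log(1/q_{b_j})=\kappa+j+2\le(j+3)\kappa$. They give
\[
\sum_{j<J}(b_j+1+11\log t)\le41k\kappa,\qquad
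\sum_{j<J}s_j\log\frac1{q_{b_j}}\le32k\kappa\sum_{j\ge0}\frac{(j+1)^2(j+3)}{2^j}=2432k\kappa .
\]
Also $\sum_jb_j/s_j\le\frac18$, and $\log(1/\zeta)=32n\log t$. Therefore
$\log(1/w_J)\le2500k\kappa+4n\log t\le8n\log t=\log(1/\zeta^{1/4})$.
\end{proof}

We show, by downward induction on $j$, that every $w_j$-thick set $U$ contains at least $2(\zeta N/2)^{b_j}$ balanced red $b_j$-cliques. The lemma follows by taking $j=0$ and $U=V$. The case $j=J$ holds by Claim~\ref{clm:budget} and \eqref{eq:size}.

Let $j<J$. Write $b=b_j$, $m=b/2$, $s=s_j$, $q=q_b$ and $Y=(\zeta N/2)^m$. By Claim~\ref{clm:budget}, Lemma~\ref{lem:pair} applies to $U$. Let $A$ and $B$ be the $2^{-b}t^{-11}w_j$-thick sets that it gives. Call a tuple in $A^m$ \emph{poor} if its vertices have fewer than $q\zeta^{b/s}|B|$ common red neighbors in $B$.

Choose $s$ vertices of $B$ independently and uniformly at random, and let $A'$ be their common red neighborhood in $A$. Then $\E|A'|\ge q^s|A|$, so $|A'|\ge q^s|A|/2$ with probability at least $q^s/2$. The expected number of poor tuples inside $A'$ is at most $q^s\zeta^bN^m$. By Markov's inequality, there are $Y$ or more of them with probability at most $q^s(2\zeta)^m<q^s/2$. So we can fix $A'$ of size at least $q^s|A|/2$ that contains fewer than $Y$ poor tuples.

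The set $A'$ is $w_{j+1}$-thick. By induction it contains at least $2Y$ balanced red $m$-cliques, and at least $Y$ of them are not poor. For each of these, the common red neighborhood in $B$ is $w_{j+1}$-thick, and so contains at least $2Y$ balanced red $m$-cliques. All pairs in $A\times B$ have type $b$. Concatenation therefore gives at least $2Y^2=2(\zeta N/2)^b$ balanced red $b$-cliques in $U$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

We start with Theorem~\ref{thm:paley}. Its proof uses only Lemmas~\ref{lem:key}--\ref{lem:criterion}, so these lemmas already give a short and self-contained proof of the conjecture of Erd\H{o}s.

\begin{proof}[Proof of Theorem~\ref{thm:paley}]
Take $\rho=\sigma=1/4$ in Lemma~\ref{lem:criterion}. Then $\beta=(8r)^{-4rk}8^{-5k}\ge r^{-24rk}$, and so $\lambda\le r^{-rk}\beta N\le\beta N/16$. The hypothesis with $A=B=\{x\}$ shows that $\lambda\ge1/2$. Since $e_{\overline\Gamma}(A,B)=|A||B|-e_\Gamma(A,B)-|A\cap B|$, both $e_\Gamma(A,B)$ and $e_{\overline\Gamma}(A,B)$ are at least $\frac12|A||B|-3\lambda\sqrt{|A||B|}$. This is at least $\frac14|A||B|$ when $|A|,|B|\ge\beta N$. Lemma~\ref{lem:criterion} now gives the first assertion.

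For a prime power $N\equiv1\pmod4$, the Paley graph joins $x,y\in\F_N$ when $\chi(x-y)=1$, where $\chi$ is the quadratic character. The matrix $(\chi(x-y))$ has norm $\sqrt N$, so we may take $\lambda=(\sqrt N+1)/2\le\sqrt N$. This is at most $r^{-25rk}N$ when $N\ge r^{50rk}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Put $\beta=(\varepsilon/2r)^{4rk}(\varepsilon/32)^{5k}$ and $h=\lceil\log(4/\varepsilon)\rceil$. With $\xi=\varepsilon/r\le1/4$, we have $\beta/2\ge\xi^{8rk+20k+1}\ge\xi^{20rk}$. Since $h+1\le5\log(1/\varepsilon)$, it follows that $\delta\le(\beta/2)^{h+1}$.

Lemma~\ref{lem:bidense}, applied to $\overline\Gamma$, gives a set $W$ with $|W|\ge(\beta/2)^hN$ such that $(W,W)$ is $(\beta,\varepsilon/16)$-dense in $\overline\Gamma$. Every $U\subseteq W$ with $|U|\ge\beta|W|$ has at least $\delta N$ vertices, and so $e_\Gamma(U,U)\ge\varepsilon|U|^2$. By Lemma~\ref{lem:criterion} with $\rho=\varepsilon$ and $\sigma=\varepsilon/16$, the induced subgraph $\Gamma[W]$ is a $(k,r)$-host. Hence so is $\Gamma$.
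\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ramsey}]
We use the following theorem of Erd\H{o}s and Szemer\'edi \cite{ES}: for every $C>0$ there are $\varepsilon\in(0,1/2]$ and $m_0$ such that every $2C$-Ramsey graph on $m\ge m_0$ vertices, and also its complement, has at least $\varepsilon m^2/2$ edges.

Let $\Gamma$ be $C$-Ramsey of order $N$. Every set of at least $\sqrt N$ vertices induces a $2C$-Ramsey graph. The number $\delta$ in Theorem~\ref{thm:density} satisfies
\[
\log(1/\delta)\le200\log^2(1/\varepsilon)\,rk\log r\le200\,c\log^2(1/\varepsilon)\log N .
\]
Also $c\log N\ge rk\log r\ge4$. So, if $c$ is small enough in terms of $C$, then $\delta N\ge\sqrt N\ge m_0$. The hypothesis of Theorem~\ref{thm:density} then holds, and $\Gamma$ is a $(k,r)$-host.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:off}]
Add isolated vertices to $H$ and increase $k$ so that $t$ and $k$ become powers of two. This changes only the constant $C$. The host will be $\Gamma(H,n)$, whose order satisfies $\log N=608\,n\log t$.

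(i) Put $\kappa=\log(2t/k)$ and $n=\lceil625k\kappa/\log t\rceil$. Since $\log t\le k\kappa$, we have $\log N=O(k\kappa)$, as required. Suppose that there is no blue induced $H$. By Lemma~\ref{lem:balanced}, there are at least $(\zeta N/2)^{2k}$ balanced red $2k$-cliques. In such a clique, every vertex lies in exactly $b/2$ edges of type $b$, for each $b=2,4,\ldots,2k$. Writing $b=2k/2^j$, we obtain
\[
\sum_b\frac b2\log\frac4{q_b}\le k\sum_{j\ge0}\frac{\kappa+j+4}{2^j}\le12k\kappa\le\log\frac1\zeta .
\]
Thus every balanced clique satisfies \eqref{eq:cheap}. By Lemma~\ref{lem:universal}, the red graph is $k$-universal in $\Gamma$.

(ii) Put $n=\lceil5rk\log(rt)/\log t\rceil$, so that $\log N=O(rk\log(rt))$. Suppose that there is no blue induced $H$. Let $\delta=1/(8rt^{14})$, and let $\mathcal U_j$ be the family of $\delta^j$-thick sets. Since $\delta\ge(rt)^{-17}$, we have $\delta^{2rk}\ge t^{-8n}=\zeta^{1/4}$.

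Let $U\in\mathcal U_j$ with $j<2rk$. Lemma~\ref{lem:pair} with $b=2$ gives $t^{-13}\delta^j$-thick sets $A,B\subseteq U$ such that every vertex of $A$ sends at least $|B|/8t$ non-blue edges to $B$. So, for one of the $r$ further colors, at least $|A|/r$ vertices of $A$ have at least $|B|/8rt$ neighbors of that color in $B$. Each of these neighborhoods lies in $\mathcal U_{j+1}$. The set of these vertices also lies in $\mathcal U_{j+1}$, so by \eqref{eq:size} there are at least $\zeta N$ of them.

Lemma~\ref{lem:cliques}, applied to the non-blue edges, now gives a color with at least $(\zeta N)^{2k}$ $2k$-cliques. Every $2k$-clique satisfies \eqref{eq:cheap}, because $q_b/4\ge1/32t$ for all $b$ and $(32t)^{-2k}\ge t^{-12k}\ge\zeta$. By Lemma~\ref{lem:universal}, this color is $k$-universal in $\Gamma$.
\end{proof}

\end{document}
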